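\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{{\bf 1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\title{A folk theorem with coarse private signals\\ and no communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider discounted repeated games in which $N\geq 3$ players receive noisy private signals and have no communication, mediator or public randomization. Under conditions which hold generically even with two signals per player, provided there are enough players, we show that every interior feasible payoff above a static Nash payoff is an exact sequential equilibrium payoff when players are patient. Earlier folk theorems for generic monitoring need either communication or large individual signal sets.
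\end{abstract}

\section*{Introduction}

This paper asks whether patient players can cooperate, without talking, when the information about their behavior is scattered among them. The standard example is Stigler's oligopoly \cite{St}: each firm learns only whether its own sales are high or low, which is far too little to estimate the prices of its rivals. When signals are public, the folk theorem for discounted games is due to Fudenberg, Levine and Maskin \cite{FLM}. With private signals there is no common history on which to coordinate, and the extension of the theorem has long been a central problem in repeated games (see the survey \cite{Ka}).

A first group of results lets the players exchange public messages. Compte \cite{Co} and Kandori and Matsushima \cite{KM} proved folk theorems in this way (see also \cite{Ob}). Because signals are pooled, their assumptions bear on what the opponents of a player know together, and each individual signal may be very coarse. At a fixed discount factor such communication can be indispensable \cite{AK}.

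Without communication, folk theorems were first obtained for special monitoring structures: almost perfect \cite{EV,HO06,Pi}, almost public \cite{HO09}, conditionally independent \cite{Ma,Ya}, or generated by anonymous random matching \cite{DSW}. See also \cite{FGHS} for a two-player prisoner's dilemma with correlated signals. The strongest general result is that of Sugaya \cite{Su}: with two players, the folk theorem holds for generic monitoring if each signal set is large enough. An earlier, unpublished version of \cite{Su} treats $N$ players, again when the signal set of each single player is large compared with the action sets. To our knowledge, the problem has remained open for generic monitoring with many players and small signal sets, even in the $N$-player prisoner's dilemma with binary signals. This is the case studied here.

We start from the idea used by Cardaliaguet and Rainer \cite{CR} to exhibit multiple mean field limits in ergodic differential games. The players compare the empirical measure of their noisy observations with the expected one, and all switch to a common punishment when the two are far apart. A deviator then either passes the test and gains little, or fails it and is punished. The punishment does not depend on who deviated, which makes the scheme suitable for coarse signals. Such tests go back to Radner's review strategies \cite{Ra}; see also \cite{CSBDJ,FL}. In \cite{CR} everybody sees the same data, there is no discounting and the equilibria are approximate. We have to dispense with these three features.

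Let us describe the result. Player $i$ has a finite action set $A_i$ and a finite signal set $Y_i$. Suppose that, for every $i$,
\be\label{count}
|A_i|\,|Y_i|\leq \prod_{k\neq i}|Y_k| \qquad\text{and}\qquad |A_i|-1\leq \sum_{k\neq i}(|Y_k|-1).
\ee
With binary signals, this allows two actions per player when $N=3$ and $N$ actions per player when $N\geq4$. We prove that, for generic monitoring, every interior feasible payoff which strictly dominates a Nash payoff of the stage game is a sequential equilibrium payoff for all discount factors close to $1$. The Nash payoff may be replaced by the vector of best reply payoffs against any pure action profile. For public good games and $N$-player prisoner's dilemmas, this determines the limit set of equilibrium payoffs completely.

The proof uses the block structure of H\"orner and Olszewski \cite{HO06}, in which the opponents of a player adjust her continuation payoff. The first inequality in \eqref{count} lets them estimate jointly both her actions and her signals, with an error that she cannot predict. Rank conditions of this kind, and the bets they allow, come from Cr\'emer and McLean \cite{CM}. The use of scores that the monitored player cannot predict comes from \cite{AMP,CZ,Co,Ob,Rah}. From \cite{Su} we take the idea of charging erroneous histories to a statistic that the player cannot steer, and from \cite{DSW} that of reporting a random sample of periods through actions. We add two devices. The first makes the outcome of each private test verifiable afterwards by the opponents. The second pools their information through noisy actions, exactly in expectation, in such a way that the monitored player never gains by jamming.

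Our assumptions exclude two-player games and conditionally independent signals. Unlike \cite{Su}, we do not in general reach the minmax payoffs, and an example shows that this is impossible under our assumptions.

Section 1 contains the assumptions, the equilibrium concepts and the reduction to a game of finite length. Section 2 states and proves the folk theorem.

\section{Notation, assumptions and equilibrium concepts}

\subsection{The game and the assumptions}

There are $N\geq3$ players, indexed modulo $N$. The finite sets $A_i$ and $Y_i$ have at least two elements, and two actions in each $A_i$ are labelled $0$ and $1$. We write $A=\prod_iA_i$ and $Y=\prod_iY_i$; the subscript $-i$ refers to all players but $i$. When $a\in A$ is played, a signal profile $y\in Y$ is drawn with probability $q(y|a)$ and player $i$ gets $g_i(a)$. She observes only $a_i$ and $y_i$. The map $g:A\to\R^N$ is arbitrary; in particular $g_i(a)$ may be the expectation of a function of $(a_i,y_i)$. The feasible set is $V={\rm conv}\,g(A)$.

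We denote by $q_k(a)\in\R^{Y_k}$ the law of $y_k$ under $a$, by $\chi(y_k)\in\R^{Y_k}$ the Dirac mass at $y_k$, and by $|\cdot|$ the Euclidean norm. Our assumptions are the following.
\begin{itemize}
\item[(H1)] For each $i$ and $a_{-i}$, the vectors $\big(q(y_i,y_{-i}|a_i,a_{-i})\big)_{y_{-i}\in Y_{-i}}$, indexed by $(a_i,y_i)\in A_i\times Y_i$, are linearly independent.
\item[(H2)] For each $i$ and $a_{-i}$, the vectors $\big(q_k(a_i,a_{-i})\big)_{k\neq i}$, indexed by $a_i\in A_i$, are linearly independent.
\item[(H3)] For each $j$ there is $a^j\in A$ such that $q_j(a^j)\notin{\cal C}_j:={\rm conv}\{q_j(a):\ a_j=a^j_j,\ a\neq a^j\}$.
\end{itemize}
Note that (H1) forces all the coordinates of every $q_i(a)$ to be positive.

\begin{Proposition}\label{prop.gen}
If \eqref{count} holds for every $i$, then {\rm (H1)--(H3)} hold for all $q$ outside a closed Lebesgue-null subset of the set of transition probabilities from $A$ to $Y$.
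\end{Proposition}

\begin{proof}
Fix $(i,a_{-i})$. Each of (H1) and (H2) says that a Gram determinant, which is a polynomial in $q$, does not vanish. So it is enough to satisfy each of them for one $q$. For (H1), let $y_i$ be uniform and let $y_{-i}$ be an injective function of $(a_i,y_i)$. For (H2), choose $|A_i|$ affinely independent points in the product of the simplices over the $Y_k$, $k\neq i$. They are linearly independent, since the coordinates of each add up to $N-1$. Finally, fix $j$ and $y_j$. Outside finitely many hyperplanes, the probabilities of $y_j$ under the various $a\in A$ are distinct, and the profile which minimizes this probability satisfies (H3).
\end{proof}

\subsection{Equilibria and threats}\label{sub.eq}

A strategy of player $i$ maps her past actions and signals to mixed actions. By Kuhn's theorem, we may also let her draw private lotteries and remember their outcomes. For $\delta\in(0,1)$, her payoff is $(1-\delta)\E\sum_{t\geq1}\delta^{t-1}g_i(a_t)$. Let $E(\delta)$ be the set of sequential equilibrium payoffs.

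Under (H1), every Nash equilibrium payoff belongs to $E(\delta)$. This is a standard consequence of the positivity of the marginals \cite{KM,Se}. Indeed, each history of a player which is consistent with her own strategy has positive probability, so a Nash strategy is optimal there. At her other histories we replace it by a best reply, under the Bayesian belief that nobody else has deviated. These beliefs are limits of those generated by small trembles. The modification changes neither the outcome nor the decision problem of any other player.

\begin{Definition}
A threat is a profile $\alpha^*$ of mixed actions such that, for each $i$, the action $\alpha^*_i$ is pure or is a best reply to $\alpha^*_{-i}$. Its threat point $e\in\R^N$ is given by $e_i=\max_{a_i}g_i(a_i,\alpha^*_{-i})$.
\end{Definition}

Every pure profile is a threat. So is every Nash equilibrium of the stage game, and its threat point is its payoff.

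\subsection{Block schemes}

For $i\neq k$, player $k$ keeps a private sign $s_{ik}\in\{-1,1\}$, which records whether she owes player $i$ a low or a high payoff. We write $s=(s_{ik})_{i\neq k}$, and $s^k=(s_{ik})_{i\neq k}$ for the signs kept by $k$. For an integer $n$, we set $n_\delta=\sum_{t=1}^n\delta^{t-1}$.

\begin{Definition}\label{def.block}
A block scheme for $v\in\R^N$ consists of an integer $n$, a number $\varrho>0$, $n$-period strategies $\sigma_k(s^k)$ and, for every $\delta$ close to $1$, transfers $X_{ik}$ with the following properties.
\begin{itemize}
\item[(i)] $X_{ik}$ is a function of $s^k$ and of the actions, signals and lotteries of player $k$ in the $n$ periods. It is bounded uniformly in $\delta$, and $s_{ik}X_{ik}\leq0$.
\item[(ii)] For all $s$ and $i$, when each $k\neq i$ plays $\sigma_k(s^k)$, every strategy of player $i$ satisfies
$$
\E\Big[\sum_{t=1}^n\delta^{t-1}g_i(a_t)+\sum_{k\neq i}X_{ik}\Big]\leq n_\delta\,u_i(s),\qquad\text{where } u_i(s):=v_i+\varrho\sum_{k\neq i}s_{ik},
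$$
and equality holds for $\sigma_i(s^i)$.
\end{itemize}
\end{Definition}

The next statement is the reduction of \cite{HO06}, with several signs per player.

\begin{Proposition}\label{prop.block}
Assume {\rm (H1)}. If $v$ has a block scheme, then $v\in E(\delta)$ for all $\delta$ close to $1$.
\end{Proposition}

\begin{proof}
Cut time into blocks of $n$ periods. The initial signs are drawn by fair coins. In each block player $k$ plays $\sigma_k(s^k)$, and then reverses $s_{ik}$ with probability $(1-\delta)|X_{ik}|/(2\varrho\delta^n)$. This is at most $1$ for $\delta$ close to $1$. By (i), given the play, the new signs $s'$ satisfy $\E\,u_i(s')=u_i(s)+(1-\delta)\delta^{-n}\sum_{k\neq i}X_{ik}$. So (ii) gives, conditionally on all that precedes the block,
$$
\E\Big[(1-\delta)\sum_{t=1}^n\delta^{t-1}g_i(a_t)+\delta^nu_i(s')\Big]\leq u_i(s),
$$
with equality if $i$ conforms. Recall that $u_i$ does not depend on the signs kept by $i$. Iterating, no strategy gives her more than $\E\,u_i(s)=v_i$, and conforming gives $v_i$. Thus $v$ is a Nash payoff, and we conclude by Subsection \ref{sub.eq}.
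\end{proof}

\section{The folk theorem}

\subsection{The main theorem}

\begin{Theorem}\label{thm.main}
Assume {\rm (H1)--(H3)} and let $e$ be a threat point. If $v$ lies in the interior of $V$ and $v_i>e_i$ for all $i$, then there is $\delta_0<1$ such that $v\in E(\delta)$ for every $\delta\in(\delta_0,1)$.
\end{Theorem}

\begin{Corollary}\label{cor}
Assume in addition that each player $i$ has a mixed action which guarantees $e_i$ against every $a_{-i}$, and that $V^*=\{v\in V:\ v\geq e\}$ has nonempty interior. Then $E(\delta)\to V^*$ in the Hausdorff distance as $\delta\to1$.
\end{Corollary}

Indeed $E(\delta)\subset V^*$, and the theorem applies to arbitrarily fine finite nets of the interior of $V^*$. For instance, take the public good game $A_i=\{0,1\}$, $g_i(a)=\frac2N\sum_ka_k-a_i$, with binary signals and any $N\geq3$. By Proposition \ref{prop.gen}, for almost every $q$ the limit of $E(\delta)$ is the whole set of feasible and individually rational payoffs.

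The threat point cannot be replaced by the minmax point in Theorem \ref{thm.main}.

\begin{Proposition}
There is a game satisfying {\rm (H1)--(H3)} in which an open set of feasible and strictly individually rational payoffs is disjoint from $E(\delta)$ for every $\delta$.
\end{Proposition}

\begin{proof}
Let $N=3$, $A_i=Y_i=\{0,1\}$ and $g(a)=(a_1(1-a_3),\,a_2a_3,\,a_1a_2)$. All minmax values are $0$, and $V\subset\R_+^3$ contains $0$ and has nonempty interior. Let ${\cal Q}$ be the convex set of those $q$ under which $y_3=1$ has probability $3/4$ if $a_1=a_2=0$, and $1/4$ otherwise.

Almost every $q\in{\cal Q}$ satisfies (H1)--(H3), by the argument of Proposition \ref{prop.gen}. Indeed, (H1) and (H2) hold for $i=1$ when $(y_1,y_2)=(y_3,a_1)$, and for $i\in\{2,3\}$ when $(y_1,y_2)=(a_i,y_3)$. Condition (H3) holds for $j=3$ with $a^3=(0,0,0)$, and the marginals $q_1,q_2$ are unconstrained.

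If player $1$ always plays $1$, or if player $2$ does, the signals of player $3$ are i.i.d.\ with parameter $1/4$. So the expected discounted average $x$ of her actions is the same under both deviations. The two deviations yield $1-x$ and $x$. Hence $v_1+v_2\geq1$ for every Nash payoff $v$, which excludes the interior points of $V$ close to $0$.
\end{proof}

\subsection{Proof of the main theorem}

We construct a block scheme for $v$. The block has two parts. In the first, the players run tests on their empirical measures, and we find transfers which make this exactly optimal. The transfer of a player depends on the joint information of her opponents. In the second, much shorter part, this information is pooled through actions.

\medskip
\noindent{\bf Constants.} Let $\alpha^*$ be a threat with threat point $e$. Choose $\eta>0$ such that $v_i-e_i\geq3\eta$ for all $i$ and $v+4\eta z\in V$ for all $z\in\{-1,1\}^N$. By rational approximation there are an integer $\ell$ and profiles $a^{z,1},\dots,a^{z,\ell}\in A$ such that
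\be\label{regime}
z_i\Big(\frac1\ell\sum_{l=1}^\ell g_i(a^{z,l})-v_i\Big)\geq3\eta\qquad\text{for all $z$ and $i$.}
\ee
By (H2) there are linear forms $\Gamma_i(a_{-i};\cdot)$ on $\prod_{k\neq i}\R^{Y_k}$ with
\be\label{Gamma}
\Gamma_i\big(a_{-i};(q_k(a))_{k\neq i}\big)=g_i(a)\qquad\text{for all }a\in A.
\ee
Let $C_0$ bound all the $|v_i-\Gamma_i|$ on families of probability vectors. Repeating the lists in \eqref{regime}, we may assume that
\be\label{ell}
N2^NC_0\leq\eta\ell.
\ee
Next choose $\ep>0$ so small that:
\begin{itemize}
\item two distinct vectors of the form $q_k(a)$, $q_k(a')$ are at distance at least $7\ep$;
\item each $q_j(a^j)$ is at distance at least $7\ep$ from ${\cal C}_j$;
\item each $\Gamma_i(a_{-i};\cdot)$ changes by at most $\eta$ when each of its $N-1$ arguments moves by at most $4\ep$.
\end{itemize}
We also fix actions $\tilde a^j_k\neq a^j_k$ for $k\neq j$, and a total order on $\{-1,1\}^N$.

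The last parameter is a large odd integer $m$, and we set $T=m^{10N}$. The letter $C$ denotes constants independent of $m$. A quantity is {\it negligible} if it is $O(m^{-d})$ for every $d$, uniformly in all the other variables. When $\nu$ ranges over the empirical measures of $T$ signals, the numbers $|\nu-q_k(a)|^2$ take at most $m^C$ values. So there is $\tau\in[9\ep^2,16\ep^2]$ such that
\be\label{gap}
\big|\,|\nu-q_k(a)|^2-\tau\,\big|\geq m^{-C_1}\qquad\text{for all such $\nu$ and all $k$, $a$,}
\ee
with $C_1$ independent of $m$.

\medskip
\noindent{\bf The strategies in the first part.} This part consists of steps $r=0,\dots,R$. In each step each player produces a bit and then {\it declares} it, by playing the action $0$ or $1$ with that label for $m$ periods. Declarations are simultaneous, and the signals received during them are never used to choose actions in the first part. The {\it memory} of a player is the list of her previous bits.

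Write $s_i:=s_{i,i+1}$. Step $0$ is only a declaration, in which the bit of player $k$ encodes $s_{k-1}$. In each later step, the declaration is preceded by an {\it observation round} of $T$ periods. There player $k$ plays i.i.d.\ according to an action $\alpha_k$ and has a reference profile $\bar a^k\in A$, both determined by her memory. She forms the empirical measure $\nu_k=\frac1T\sum_t\chi(y_{k,t})$, and her bit is $1$ if and only if
$$
|\nu_k-q_k(\bar a^k)|^2>\tau.
$$

To define $\alpha_k$ and $\bar a^k$, player $k$ maintains a set $\Omega_k\subset\{-1,1\}^N$, initially $\{z:\ z_{k-1}=s_{k-1}\}$. The steps $r\geq1$ form $m^N$ {\it cycles}. A cycle consists of $N2^N$ veto steps, one for each pair $(z,j)$, followed by $\ell$ main steps.
\begin{itemize}
\item In the veto step $(z,j)$, all reference profiles are $a^j$. Player $j$ plays $a^j_j$. Each $k\neq j$ plays $a^j_k$ if $z\in\Omega_k$, and $\tilde a^j_k$ otherwise. If the bit of $j$ is $1$, she removes $z$ from $\Omega_j$. The other sets do not change.
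\item In the $l$-th main step, if $\Omega_k$ has first element $z$, then $\bar a^k=a^{z,l}$ and $\alpha_k=a^{z,l}_k$. Player $k$ empties $\Omega_k$ if her bit is $1$. If $\Omega_k$ is already empty, she {\it plays the threat}: $\alpha_k=\alpha^*_k$, she runs no test and her bit is $0$.
\end{itemize}
Thus $R=m^N(N2^N+\ell)$, and the first part lasts $n_1=m+R(T+m)$ periods.

In each observation round, player $k$ also draws a uniformly random set $S_k$ of $T/m$ periods, independent of everything else. Her {\it message} $M_k$ consists of
\begin{itemize}
\item her signs $s^k$ and all her bits;
\item her actions and signals during all the declarations;
\item for each observation round, $\nu_k$, $S_k$ and $(a_{k,t},y_{k,t})_{t\in S_k}$.
\end{itemize}
We encode it as a string of $b\leq Cn_1(\log m)/m$ binary digits.

\medskip
\noindent{\bf Estimators.} Until the end of the proof of Lemma \ref{lem.sign}, we fix a player $i$ and assume that the others follow the strategies above. By (H1), to each scalar or vector function $F(a,y_i)$ we can associate, linearly, a function $F^\sharp(a_{-i},y_{-i})$ such that
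\be\label{sharp}
\E\big[F^\sharp(a_{-i},y_{-i})\,\big|\,a,y_i\big]=F(a,y_i)\qquad\text{for all }(a,y_i).
\ee
We use \eqref{sharp} with two $\sigma$-fields. For a given observation round, ${\cal H}$ is generated by the past and by the action profiles and the signals of $i$ in that round. The $\sigma$-field ${\cal G}$ is generated by all the variables of the first part, except the signals received by the opponents during declarations. The opponents' signals in an observation round do not affect the actions of that round, and their signals in declarations affect no action of the first part. Hence, for any strategy of $i$, the former given ${\cal H}$, and the latter given ${\cal G}$, are independent across periods, with laws $q(\cdot\,|a_t,y_{i,t})$.

Consider a declaration, with periods $t=1,\dots,m$, and set
$$
I=\1_{a_{i,1}\notin\{0,1\}}+\sum_{t=2}^m\sum_{c\in A_i}\1_{a_{i,1}=c}\,\1_{a_{i,t}\neq c}.
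$$
Thus $I=0$ exactly when player $i$ declares some bit. Let $\hat I$ be obtained by applying $\sharp$ to each indicator. Then $\E[\hat I|{\cal G}]=I$ and $|\hat I|\leq Cm$.

To read the declared bit, fix $\gamma>0$ such that $x:=\frac12+\gamma(\1_{a_i=1}-\1_{a_i\neq1})^\sharp$ takes values in $[0,1]$. Let ${\rm Maj}(x_1,\dots,x_m)$ be the probability that a majority of $m$ independent Bernoulli variables with these parameters equal $1$. Set
$$
\zeta_0={\rm Maj}(\tfrac12-\gamma,\dots,\tfrac12-\gamma),\qquad B=\frac{{\rm Maj}(x_1,\dots,x_m)-\zeta_0}{1-2\zeta_0},\qquad\bar B=\E[B|{\cal G}].
$$
The number $\zeta=\zeta_0/(1-2\zeta_0)$ is exponentially small in $m$. Since ${\rm Maj}$ is affine in each variable,
\be\label{B}
-\zeta\leq B\leq1+\zeta,\qquad\text{and $\bar B$ equals the declared bit on }\{I=0\}.
\ee

Consider now an observation round, and let $S=\bigcap_{k\neq i}S_k$. A given period lies in $S$ with probability $p=m^{1-N}$, and two distinct periods do with a probability $p_2\geq p^2/2$. For a function $f$ of $(a_{-i},y_{-i})$, with value $f_t$ in period $t$, the quantity
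$$
\langle f\rangle=\frac1{pT}\sum_{t\in S}f_t
$$
can be computed from the messages $M_{-i}$. Define $\xi=(\xi_k)_{k=1}^N$ and $\Delta$ by
$$
\xi_k=\chi(y_k)-(q_k(a))^\sharp\quad(k\neq i),\qquad\xi_i=\big(\chi(y_i)-q_i(a)\big)^\sharp,\qquad\Delta=\langle\xi\rangle.
$$
The vector $\Delta$ estimates the noise in all the empirical measures, including that of player $i$. We have $\E[\xi|a]=0$ for every $a$. So the $\xi_t$ are martingale differences under any strategy of $i$, and they are independent of $S$. Therefore
\be\label{var}
\E|\Delta|^2=\frac1{pT^2}\sum_{t=1}^T\E|\xi_t|^2.
\ee

\medskip
\noindent{\bf The transfer of one step.} Fix a step $r\geq1$. The memories of the opponents are read from $M_{-i}$. We attribute to player $i$ an arbitrary memory $\omega\in\{0,1\}^r$ and an arbitrary bit $\beta\in\{0,1\}$. All the actions $\alpha_k$ and reference profiles are then determined. The step is {\it mixing} if $\alpha_i$ is not pure. In that case $\alpha_i=\alpha_i^*$ is a best reply to $\alpha^*_{-i}$. With $G(a_i)=g_i(a_i,\alpha_{-i})$, we estimate the payoff of $i$ by
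$$
\hat g=\left\{\begin{array}{ll}
\Gamma_i\big(\alpha_{-i};(\nu_k)_{k\neq i}\big)&\text{if no opponent plays the threat,}\\[2pt]
e_i&\text{if the step is mixing and all the opponents play the threat,}\\[2pt]
\langle G^\sharp\rangle&\text{otherwise.}
\end{array}\right.
$$
In all cases $|\hat g|\leq Cm^{N-1}$.

When nobody plays the threat, $\alpha$ is a pure profile, and we say that the {\it correct bit} of player $k$ is $1$ if $q_k(\alpha)\neq q_k(\bar a^k)$, and $0$ otherwise. We call the step {\it bad} in the following three cases:
\begin{itemize}
\item[(a)] $s_i=1$, nobody plays the threat, and the bit of some player ($\beta$ for player $i$) is not correct;
\item[(b)] $s_i=-1$, it is a veto step $(z,j)$ with $j\neq i$, some $k\notin\{i,j\}$ has $z\notin\Omega_k$, and the bit of $j$ is $0$;
\item[(c)] $s_i=-1$, all the opponents play the threat, and $\hat g>e_i+\eta$.
\end{itemize}
A mixing step is never bad. Let ${\cal E}(\beta)$ be the event that the step is bad and $|\Delta|\leq\ep$. In a step which is not mixing, set
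$$
Z=|\nu_i-q_i(\bar a^i)|^2-\tau,
$$
so that the true bit of $i$ is $\1_{Z>0}$. The first lemma says that ${\cal E}$ remains unlikely in the eyes of player $i$, however unusual her own signals are.

\begin{Lemma}\label{lem.audit}
Fix a step which is not mixing, the past, and a pure strategy of player $i$. There is an event ${\cal A}$, whose conditional probability given any history of $i$ up to the end of the step is negligible, such that:
\begin{itemize}
\item if $s_i=-1$, then ${\cal E}(0)={\cal E}(1)\subset{\cal A}$;
\item if $s_i=1$ and $i$ plays $\alpha_i$ throughout the observation round, then ${\cal E}(\1_{Z>0})\subset{\cal A}$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $\bar q_k=\frac1T\sum_tq_k(a_t)$, and let ${\cal A}$ be the event that one of the inequalities
$$
|\Delta_k-(\nu_k-\bar q_k)|\leq\ep\quad(k=1,\dots,N),\qquad\Big|\langle G^\sharp\rangle-\frac1T\sum_tG(a_{i,t})\Big|\leq\eta
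$$
fails. We use Hoeffding's inequality \cite{Ho}: the mean of $n$ variables bounded by $H$, which are either independent or drawn without replacement from a finite list, deviates from its expectation by more than $x$ with probability at most $2\exp(-nx^2/2H^2)$.

First condition on all actions and signals of the round, and let $(f_t)$ be bounded by $C$. Enumerate the opponents and let $U_l$ be $m^l/T$ times the sum of $f_t$ over the intersection of their first $l$ sets. Then $U_0=\frac1T\sum_tf_t$ and $U_{N-1}=\langle f\rangle$. Given the first $l-1$ sets, $U_l$ is the mean of $T/m$ draws without replacement from a list with mean $U_{l-1}$, bounded by $Cm^{N-2}$. So, for fixed $x>0$ and large $m$, $|\langle f\rangle-U_0|>x$ has probability at most $e^{-m^2}$.

Next, $\frac1T\sum_t\xi_{k,t}-(\nu_k-\bar q_k)$ and $\frac1T\sum_t(G^\sharp_t-G(a_{i,t}))$ are averages of $T$ bounded terms of the form $\pm(F^\sharp-F)$. These are independent and centered given ${\cal H}$. Altogether $\P({\cal A}|{\cal H})\leq Ce^{-m^2}$. Each sequence of signals of $i$ in the declaration has conditional probability at least $C^{-m}$, because the marginals are positive. So the probability of ${\cal A}$ given her history up to the end of the step is at most $C^{m+1}e^{-m^2}$, which is negligible.

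Outside ${\cal A}$, the inequality $|\Delta|\leq\ep$ implies $|\nu_k-\bar q_k|\leq2\ep$ for all $k$. As $3\ep\leq\sqrt\tau\leq4\ep$, the test of player $k$ then gives $0$ if $\bar q_k=q_k(\bar a^k)$, and $1$ if $|\bar q_k-q_k(\bar a^k)|\geq7\ep$. If the pure profile $\alpha$ is played throughout, all true bits are therefore correct, which excludes (a) for $\beta=\1_{Z>0}$. In the situation of (b), $\bar q_j\in{\cal C}_j$ whatever $i$ does, so the bit of $j$ is $1$. In the situation of (c), $G\leq e_i$, so $\hat g=\langle G^\sharp\rangle\leq e_i+\eta$. This excludes (b) and (c).
\end{proof}

With $w=\chi(y_i)-q_i(\bar a^i)$, we have $Z=T^{-2}\big(\sum_t|w_t|^2+\sum_{t\neq t'}w_t\cdot w_{t'}\big)-\tau$. Hence
$$
\hat Z:=\frac1{T^2}\Big(\frac1p\sum_{t\in S}(|w|^2)^\sharp_t+\frac1{p_2}\sum_{t,t'\in S,\ t\neq t'}w^\sharp_t\cdot w^\sharp_{t'}\Big)-\tau
$$
satisfies $\E[\hat Z|{\cal H}]=Z$ and $|\hat Z|\leq Cm^{2N}$. The transfer of step $r$ is
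$$
\phi_r(\omega,\beta)=\phi^0_r+T(v_i-\hat g)+\psi(\beta),\qquad\phi_r^0=\sum_t\big(v_i-(g_i^\sharp)_t\big)-\hat I,
$$
where the last sum runs over the periods of the declaration. In a mixing step, $\psi=0$. In any other step,
\be\label{psi}
\psi(\beta)=-m^{-N}T\big\langle(\1_{a_i\neq\alpha_i})^\sharp\big\rangle+m^{-4N}\beta\hat Z-s_i\,m^{12N}\Big(\frac{|\Delta|^2}{\ep^2}+\1_{{\cal E}(\beta)}\Big)-c.
\ee
The first term makes the action $\alpha_i$ strictly optimal. The second is a bet which makes the declaration of the true bit strictly optimal. The third will give the total transfer the right sign. The number $c$ depends only on $r$ and the memories. It is chosen so that $\psi(\1_{Z>0})$ has mean zero when everybody behaves as these memories prescribe. By \eqref{var} and Lemma \ref{lem.audit}, $|c|\leq Cm^{3N}$.

Let
$$
\Pi_r(\omega)=\sum_{t\text{ in step }r}\big(g_i(a_t)-v_i\big)+(1-B)\,\phi_r(\omega,0)+B\,\phi_r(\omega,1).
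$$

\begin{Lemma}\label{lem.step}
Let $m$ be large. Conditionally on the past, every strategy of player $i$ in step $r$ satisfies
$$
\E\,\Pi_r(\omega)\leq-\tfrac12\P(I\geq1),
$$
and $\E\,\Pi_r(\omega)=0$ if she behaves as the memory $\omega$ prescribes.
\end{Lemma}

\begin{proof}
In the first and third cases of the definition of $\hat g$, \eqref{Gamma} and \eqref{sharp} show that $T\hat g$ has the same mean as the total payoff of the observation round, whatever $i$ does. In the second case, that payoff has mean at most $Te_i$, with equality if she plays $\alpha_i^*$. So the terms of $\Pi_r(\omega)$ other than $\psi$ have mean at most $-\E I$, and mean $0$ under the prescribed behavior. This proves the lemma for a mixing step. By \eqref{B} and the choice of $c$, it also proves the equality in the other steps.

It remains to bound the mean of $(1-B)\psi(0)+B\psi(1)$ under a pure strategy, in a step which is not mixing. Since $\psi(0)$ and $\psi(1)$ are ${\cal G}$-measurable, we may replace $B$ by $\bar B$. Write $\P'$, $\E'$ for the pure strategy, and $\P$, $\E$ for the prescribed one. Let $D$ be the number of periods of the observation round with $a_{i,t}\neq\alpha_i$. Let $\beta'=1$ if her first action in the declaration is $1$, and $\beta'=0$ otherwise. Finally let ${\cal L}=\{D=0,\ \beta'\neq\1_{Z>0}\}$. We compare the means of the terms of \eqref{psi} under $\P'$ and $\P$.

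\smallskip
{\bf The first term.} Its mean is $-m^{-N}\E'D$ under $\P'$, and $0$ under $\P$.

\smallskip
{\bf The quadratic term.} In \eqref{var}, the conditional mean of $|\xi_t|^2$ given $a_{i,t}$ is a fixed bounded function of $a_{i,t}$. So the mean of this term changes by at most
$$
Cm^{12N}\,\frac{\E'D}{pT^2}\leq Cm^{-7N}\E'D.
$$

\smallskip
{\bf The bet.} We have $\bar B=\beta'$ on $\{I=0\}$, and $\beta'$ is ${\cal H}$-measurable. Hence
$$
\E'[\bar B\hat Z]\leq\E'[\beta'Z]+Cm^{2N}\P'(I\geq1),\qquad\E[\bar B\hat Z]=\E[Z^+].
$$
By \eqref{gap}, $\beta'Z\leq Z^+-m^{-C_1}\1_{\cal L}$. The two laws of the observation round agree as long as the strategy prescribes $\alpha_i$, so $\E'Z^+\leq\E Z^++C\P'(D\geq1)$. The mean of the bet therefore increases by at most
$$
Cm^{-4N}\E'D-m^{-4N-C_1}\P'({\cal L})+Cm^{-2N}\P'(I\geq1).
$$

\smallskip
{\bf The indicator term.} Let ${\cal D}$ be the event that, at some time in the step, the pure strategy selects an action other than the prescribed one. This event is determined by the history of $i$. The laws $\P$ and $\P'$ agree outside ${\cal D}$, and so $\P({\cal D})=\P'({\cal D})$. We apply Lemma \ref{lem.audit}.

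If $s_i=-1$, the term lies between $0$ and $m^{12N}\1_{\cal A}$ under both laws. Its mean increases by at most $m^{12N}\P'({\cal A}\cap{\cal D})$. If $s_i=1$, it is at most $m^{12N}\zeta$ under $\P'$, by \eqref{B}, and at least $-m^{12N}\1_{\cal A}$ under $\P$. Its mean increases by at most $m^{12N}\big(\zeta\P'({\cal D})+\P({\cal A}\cap{\cal D})\big)$. In both cases the increase is at most a negligible multiple of
$$
\P'({\cal D})\leq\E'D+\P'({\cal L})+\P'(I\geq1).
$$

\smallskip
{\bf Conclusion.} Adding these bounds to $-\E'I$, we obtain
$$
\E'\Pi_r(\omega)\leq-(1-o(1))\Big(m^{-N}\E'D+m^{-4N-C_1}\P'({\cal L})+\P'(I\geq1)\Big)
$$
as $m\to\infty$, uniformly in the step, the memories and the strategy.
\end{proof}

We now add up the steps. Let $B_r$ and $I_r$ be the variables $B$ and $I$ of step $r$, and put $B_r(1)=B_r$ and $B_r(0)=1-B_r$. For $\omega=(\omega_0,\dots,\omega_R)\in\{0,1\}^{R+1}$, define
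$$
\Phi(\omega)=\phi_0^0+\sum_{r=1}^R\phi_r\big((\omega_0,\dots,\omega_{r-1}),\omega_r\big),\qquad W(\omega)=\prod_{r=0}^RB_r(\omega_r),\qquad\Phi_i=\sum_\omega W(\omega)\Phi(\omega).
$$
Here $\phi_0^0$ is defined like the other $\phi_r^0$. By \eqref{B},
\be\label{W}
\sum_\omega W(\omega)=1,\qquad\sum_\omega|W(\omega)|\leq(1+2\zeta)^{R+1}.
\ee
So the negative weights have negligible total mass. The transfer $\Phi_i$ is a function of $M_{-i}$, and $\Phi(\omega)$, $\Phi_i$ and $\Pi_r(\omega)$ are all bounded by $m^C$.

\begin{Lemma}\label{lem.opt}
Let $m$ be large. For all signs $s$, every strategy of player $i$ satisfies
$$
\E\Big[\sum_{t=1}^{n_1}\big(g_i(a_t)-v_i\big)+\Phi_i\Big]\leq0,
$$
with equality for her prescribed strategy.
\end{Lemma}

\begin{proof}
Step $0$ contributes $-\E I_0$. Summing out the later coordinates of $\omega$, step $r\geq1$ contributes
$$
\E\sum_{\omega\in\{0,1\}^r}\Big(\prod_{r'<r}B_{r'}(\omega_{r'})\Big)\pi_r(\omega),
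$$
where $\pi_r(\omega)$ is the conditional mean of $\Pi_r(\omega)$ given the past. This conditional mean depends only on the history of $i$ and the memories of the opponents. It is thus ${\cal G}$-measurable, and by conditional independence we may replace each $B_{r'}$ by $\bar B_{r'}$.

Let $r_0$ be the first step with $I_r\geq1$ (infinite if there is none). On $\{r_0\geq r\}$, \eqref{B} shows that the new weights form the Dirac mass at the list of declared bits. By Lemma \ref{lem.step}, this event contributes at most $-\frac12\P(r_0=r)$. On $\{r_0<r\}$, we use $-m^C\leq\pi_r\leq0$ and the fact that the negative weights have negligible mass, as in \eqref{W}. This event contributes at most a negligible multiple of $\P(r_0\leq R)$. As $R\leq Cm^N$, the total is at most $(-\frac12+o(1))\P(r_0\leq R)\leq0$.

Under the prescribed strategy, $r_0=\infty$, the declared bits form the true memory, and every step contributes $0$.
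\end{proof}

The next lemma gives the sign of the transfer. Its last case is the counterpart of the argument of \cite{CR}: a player either passes the tests and gains little, or triggers the common punishment. Set $\eta_1=\eta\ell/\big(2(N2^N+\ell)\big)$.

\begin{Lemma}\label{lem.sign}
For large $m$, we have $s_i\Phi_i\leq-\eta_1n_1$ for every $M_{-i}$ which can occur under some strategy of player $i$.
\end{Lemma}

\begin{proof}
Fix such messages and fix $\omega\in\{0,1\}^{R+1}$. In each step, $\phi_r^0$, $c$ and the first two terms of \eqref{psi} are $O(T/m)$. Hence
\be\label{signeq}
s_i\Phi(\omega)\leq T\sum_{r=1}^Rs_i(v_i-\hat g_r)-m^{12N}\sum_{r\text{ not mixing}}\Big(\frac{|\Delta_r|^2}{\ep^2}+\1_{{\cal E}_r(\omega_r)}\Big)+CTm^{N-1},
\ee
where the index $r$ refers to the step. We claim that
\be\label{claim}
s_i\Phi(\omega)\leq-T\big(\eta\ell m^N-Cm^{N-1}\big).
\ee

{\bf Some step is bad.} Then the second sum in \eqref{signeq} is at least $1$. The first term is at most $CTRm^{N-1}\leq Cm^{12N-1}$. So $s_i\Phi(\omega)\leq-m^{12N}/2$, which implies \eqref{claim}.

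\smallskip
{\bf No step is bad and $s_i=1$.} Let $z^*$ be the only vector which lies in all the initial sets $\Omega_k$, the set $\Omega_i$ being given by $\omega_0$. Then $z^*_i=1$. By (H3), the correct bit of $j$ in the veto step $(z,j)$ is $1$ exactly when $z\notin\Omega_k$ for some $k\neq j$. By induction on the steps, all bits are correct, all the sets equal $\{z^*\}$ after the veto steps of the first cycle, and they never change again.

In the $l$-th main step of a cycle the opponents' bits are $0$, so $|\nu_k-q_k(a^{z^*,l})|\leq4\ep$ for $k\neq i$. By \eqref{Gamma} and the choice of $\ep$, $\hat g\geq g_i(a^{z^*,l})-\eta$. In a veto step, $|v_i-\hat g|\leq C_0$. By \eqref{regime} and \eqref{ell}, each cycle contributes at most $-3\eta\ell+\eta\ell+\eta\ell=-\eta\ell$ to the first sum in \eqref{signeq}. This gives \eqref{claim}.

\smallskip
{\bf No step is bad and $s_i=-1$.} The sets $\Omega_k$, $k\neq i$, can only shrink. So at most $N2^N$ cycles change one of them, and these cycles contribute at most $Cm^{N-1}$ to the first sum. Consider any other cycle. If $z\in\Omega_j\setminus\Omega_k$ for two opponents $j$ and $k$, then $j$ removes $z$ in the step $(z,j)$, because (b) does not occur. Hence all the opponents have the same set $\Omega$ during the cycle.

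If $\Omega$ is empty, then $\hat g\leq e_i+\eta\leq v_i-2\eta$ in the main steps, because (c) does not occur. Otherwise let $z$ be its first element. We have $z_i=-1$, since $z\in\Omega_{i+1}$. The opponents' bits in the main steps are $0$, since their sets do not change. So $\hat g\leq g_i(a^{z,l})+\eta$ in the $l$-th main step. In both cases the cycle contributes at most $-\eta\ell$, as before, and \eqref{claim} follows.

\smallskip
By \eqref{W}, the bound \eqref{claim} also holds for $s_i\Phi_i$, up to a negligible error. Since $n_1\sim Tm^N(N2^N+\ell)$, the lemma follows.
\end{proof}

No single player knows $M_{-i}$. The last lemma replaces $\Phi_i$ by transfers that the opponents can compute separately.

\begin{Lemma}\label{lem.pool}
For large $m$, the first part can be completed into a block scheme for $v$, with $\varrho=\eta_1/(2N)$.
\end{Lemma}

\begin{proof}
{\bf The strategies in the second part.} Let $L=\lceil(\log m)^2\rceil$, and let $\theta>0$ be a small constant, independent of $m$. For each sender $k$, receiver $j\neq k$, position $l\leq b$ and digit $d\in\{0,1\}$, there is a slot $(k,j,l,d)$ of $L$ periods. The slot is {\it active} if the $l$-th digit of $M_k$ is $d$. In an inactive slot the players play $a^j$. In an active slot they do the same, except that $k$ plays $\tilde a^j_k$ with probability $\theta$, independently in each period. The second part lasts $n_2=2N(N-1)bL=o(n_1)$ periods. This defines the strategies $\sigma_k(s^k)$, with $n=n_1+n_2$.

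\smallskip
{\bf Enforcing the slots.} Fix a player $i$ and a slot with sender $k$ and receiver $j$. By (H2) there are functions $f_{k'}$ on $Y_{k'}$, $k'\neq i$, such that
$$
g_i(a_i,a^j_{-i})+\sum_{k'\neq i}f_{k'}\cdot q_{k'}(a_i,a^j_{-i})=-\1_{i\neq k}\,\1_{a_i\neq a_i^j}\qquad\text{for all }a_i\in A_i.
$$
For each period $t$ of the slot, we include in $X_{ik'}$ the term $\delta^{t-1}f_{k'}(y_{k',t})-s_{ik'}\|f_{k'}\|_\infty$, which has the sign required in Definition \ref{def.block}. With these terms, the sender is indifferent between all her actions. For $\theta$ small, every other player $i$ prefers $a^j_i$, whether the slot is active or not.

Consequently, given the first part, the discounted payoff of $i$ in the second part plus these terms has mean at most some number $Q_i(M_{-i})$, with $|Q_i|\leq Cn_2$. Equality holds if she conforms, whatever her own message.

\smallskip
{\bf The amount to be paid.} For $t\leq n_1$, let $J_t=(g_i^\sharp)_t$ in a declaration and $J_t=p^{-1}\1_{t\in S}\,(g_i^\sharp)_t$ in an observation round. Then $\E J_t=\E g_i(a_t)$ under every strategy of $i$. Define the following function of $M_{-i}$:
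\be\label{Psi}
\Psi_i=\Phi_i+\sum_{t=1}^{n_1}(1-\delta^{t-1})J_t-Q_i+n_\delta u_i(s)-n_1v_i.
\ee
It is bounded by $m^C$, uniformly in $\delta$. We have $|nu_i(s)-n_1v_i|\leq\eta_1n_1/2+Cn_2$. So Lemma \ref{lem.sign} gives $s_i\Psi_i\leq-1$ when $m$ is large and $\delta$ is then close enough to $1$. On families of strings which cannot occur as messages, we set $\Psi_i=-s_i$.

\smallskip
{\bf Paying it.} Let $j=i+1$. This player knows $s_i$ and $M_j$. Write $M=(M_k)_{k\notin\{i,j\}}$ for the messages she lacks. By (H3) there is $h:Y_j\to(0,1)$ whose mean under $q_j(a^j)$ is smaller than its mean under every element of ${\cal C}_j$.

Consider a slot with receiver $j$ and sender $k\neq i$. For $\theta$ small, the action $a_i^j$ minimizes the mean of $h(y_j)$ among the actions of $i$, whether the slot is active or not. Let $\mu_0<\mu_1$ be these minimal means in the inactive and active cases; they depend on $k$. For $l\leq b$ and $d\in\{0,1\}$, set
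$$
\Theta_{k,l}(d)=\prod_{t\in(k,j,l,d)}\frac{h(y_{j,t})}{\mu_1}\quad\text{if }s_i=1,\qquad\quad
\Theta_{k,l}(d)=\prod_{t\in(k,j,l,1-d)}\frac{1-h(y_{j,t})}{1-\mu_0}\quad\text{if }s_i=-1.
$$
If $i$ conforms, then given the first part, $\Theta_{k,l}(d)$ has mean $1$ when $d$ is the $l$-th digit of $M_k$. Otherwise its mean is some $\epsilon_k\leq\epsilon:=e^{-L/C}$.

For a family $M'$ of strings, with digits $M'_{k,l}$, let $\Theta(M')=\prod_{k\notin\{i,j\}}\prod_{l\leq b}\Theta_{k,l}(M'_{k,l})$. If $i$ conforms, its conditional mean is $K(M,M')$, where $K$ is the tensor product of $(N-2)b$ matrices of the form
$\left(\begin{smallmatrix}1&\epsilon_k\\ \epsilon_k&1\end{smallmatrix}\right)$.
Moreover $\Theta(M')$ is a product of positive factors attached to distinct periods. A deviation of $i$ can only raise the conditional mean of each factor if $s_i=1$, and can only lower it if $s_i=-1$. Conditioning backwards in time, we get for every strategy of $i$
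\be\label{mono}
s_i\Big(\E\big[\Theta(M')\,\big|\,\text{first part}\big]-K(M,M')\Big)\geq0.
\ee

The matrix $K$ is invertible. In the operator norm associated with the supremum norm,
$$
\|K^{-1}-{\rm Id}\|\leq(1-\epsilon)^{-(N-2)b}-1,
$$
which is negligible. So, for large $m$, the function $\tilde\Psi=K^{-1}\Psi_i(M_j,\cdot)$ is within distance $1$ of $\Psi_i(M_j,\cdot)$, and $s_i\tilde\Psi\leq0$. We add to $X_{ij}$ the term
$$
\sum_{M'}\tilde\Psi(M')\,\Theta(M').
$$
Player $j$ can compute it, it has the required sign, and it is bounded uniformly in $\delta$. By \eqref{mono}, its conditional mean is at most $(K\tilde\Psi)(M)=\Psi_i(M_{-i})$, with equality if $i$ conforms.

\smallskip
{\bf Conclusion.} Condition (i) of Definition \ref{def.block} holds. By \eqref{Psi} and Lemma \ref{lem.opt}, every strategy of $i$ satisfies
\begin{align*}
\E\Big[\sum_{t=1}^n\delta^{t-1}g_i(a_t)+\sum_{k\neq i}X_{ik}\Big]&\leq\E\Big[\sum_{t=1}^{n_1}\delta^{t-1}g_i(a_t)+Q_i+\Psi_i\Big]\\
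&=\E\Big[\sum_{t=1}^{n_1}\big(g_i(a_t)-v_i\big)+\Phi_i\Big]+n_\delta u_i(s)\ \leq\ n_\delta u_i(s).
\end{align*}
Both inequalities are equalities for $\sigma_i(s^i)$. This is condition (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Fix $m$ large enough for Lemmas \ref{lem.step}--\ref{lem.pool} to hold for every player. Lemma \ref{lem.pool} provides a block scheme for $v$, and Proposition \ref{prop.block} then shows that $v\in E(\delta)$ for all $\delta$ close to $1$.
\end{proof}

\end{document}
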